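\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,pifont}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathbf D}
\newcommand{\A}{\mathsf A}
\newcommand{\g}{\mathsf g}

\title{Desingularization of time-periodic point vortex motion\\ for the SQG equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
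We study the inviscid surface quasi-geostrophic equation in the plane, in the half-plane and in bounded domains. We prove that every non-degenerate periodic or relative periodic orbit of its point vortex system is followed, for all times, by a time-periodic solution made of concentrated patches. The number of vortices and their signs are arbitrary, and the admissible core sizes have density one at zero. In particular, leapfrogging SQG patches exist for all times. We build on the desingularization scheme of Hassainia, Hmidi and Roulley for the Euler equations. The new difficulty is the logarithmic dispersion of the patch boundary. Instead of reducing the linearized operator to constant coefficients, we use KAM curves of its symbol as barriers against the transfer to high frequencies.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the inviscid surface quasi-geostrophic (SQG) equation
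\begin{equation}\label{SQG}
\partial_t\vartheta+u\cdot\nabla\vartheta=0,\qquad u=\nabla^\perp\psi,\qquad \psi=2\pi(-\Delta_{\D})^{-\frac12}\vartheta .
\end{equation}
Here $\nabla^\perp=(-\partial_2,\partial_1)$, the domain $\D$ is the plane, the upper half-plane or a bounded $C^2$ domain, and $\Delta_\D$ is the Dirichlet Laplacian. Constantin, Majda and Tabak \cite{CMT} proposed \eqref{SQG} as a planar model of three-dimensional vortex stretching. It is the case $\alpha=1$ of the family of active scalar equations with kernel $|x-y|^{-\alpha}$, $0<\alpha<2$, which tends to the Euler equations as $\alpha\to0$. Yudovich's theory has no counterpart for \eqref{SQG}. Patches with regular boundary exist locally in time \cite{Rod,Gan}, and the global ones have to be constructed.

Most of the known global patches move rigidly. Rotating patches near the disc were found by Castro, C\'ordoba and G\'omez-Serrano \cite{CCG}. Relative equilibria of point vortices were desingularized into patches by Hmidi and Mateu \cite{HM} for $\alpha<1$, and then by Cao, Qin, Zhan and Zou \cite{CQZZ} and Hassainia and Wheeler \cite{HW} in ranges containing $\alpha=1$; see \cite{ADDMW} for smooth vortices. Non-rigid patches close to a single disc were obtained with KAM methods by Hassainia, Hmidi and Masmoudi \cite{HHM21} for $0<\alpha<\frac12$, and by G\'omez-Serrano, Ionescu and Park \cite{GIP} for $1<\alpha<2$. Neither range contains SQG. For unbounded SQG fronts, global solutions come from dispersive decay \cite{HSZ}, which is absent on a closed curve.

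Concentrated solutions are expected to obey a point vortex system. For $\alpha<1$ this has been justified on finite time intervals \cite{GR,Ros}. The difficulty is that a patch of size $\eps$ and fixed strength evolves on the time scale $\eps^{2+\alpha}$, much shorter than the time scale of the vortex motion. It is natural to ask whether a non-rigid motion of SQG point vortices, such as leapfrogging, can be followed by a solution of \eqref{SQG} for all times.

For the Euler equations, the corresponding question was answered for the leapfrogging quartet by Hassainia, Hmidi and Masmoudi \cite{HHM23}, and for a single vortex in a bounded domain by Hassainia, Hmidi and Roulley \cite{HHR}. Leapfrogging rings are constructed in \cite{GHH}, and periodic motions near dipoles in \cite{FHM}. Our starting point is the strategy of \cite{HHM23,HHR}. One writes the contour equation around the periodic orbit, builds an approximate solution accurate enough to compensate the degeneracy of the time direction, inverts the modes $\pm1$ through a periodic ODE, and discards a small set of parameters. We carry this out for SQG. The notion of non-degeneracy below is the usual one, modulo symmetries; see Definition \ref{def:nd}.

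\begin{theorem}\label{thm:intro}
Let $a=(a_1,\dots,a_n)$ be a non-degenerate $T$-periodic orbit of the SQG point vortex system in $\D$, with strengths $\Gamma_k\neq0$, in a fixed or rigidly moving frame. Let $s\in\mathbb N$. There is a set $\mathscr C\subset(0,1)$ with
$$|(0,\delta)\setminus\mathscr C|=O(\delta^5)\quad\text{as }\delta\to0$$
such that, for every $\eps\in\mathscr C$, equation \eqref{SQG} has a global weak solution which in that frame reads
$$\vartheta(t)=\sum_{k=1}^n\frac{\Gamma_k}{\pi\eps^2}\mathbf 1_{D_k(t)},\qquad D_k(t+T)=D_k(t),\qquad |D_k(t)|=\pi\eps^2 .$$
For all $t\in\R$, the boundary of $D_k(t)$ is $O(\eps^2)$-close in $C^s$ to the circle of center $a_k(t)$ and radius $\eps$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item We know of no earlier all-time desingularization of a non-rigid point vortex motion for $\alpha>0$. Nor do we know of earlier global SQG solutions made of bounded patches whose motion is not rigid.
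\item The regularity $s$ is arbitrary but finite, and $\mathscr C$ depends on it. Nothing is claimed about stability or about the excluded values of $\eps$.
\end{enumerate}
\end{remark}

The hypothesis can be checked in the two settings of \cite{HHM23,HHR}. This is done in Section \ref{sec:appl}.

\begin{coro}\label{cor:leap}
Consider the leapfrogging motions of two coaxial SQG vortex pairs in the plane, with prescribed positive strengths in the upper half-plane. Up to dilation they form a one-parameter family. Outside a discrete set of parameters, they are followed for all times by four patches whose motion is periodic in a translating frame.
\end{coro}

\begin{coro}\label{cor:bounded}
In every bounded $C^2$ domain, the orbits of a single vortex close to the outer boundary are periodic. Outside a discrete set of energies, they are followed for all times by a time-periodic patch.
\end{coro}

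Let us explain what changes with respect to \cite{HHM23,HHR}. For Euler patches the linearized operator is a transport operator plus the Hilbert transform, and a change of variables makes its coefficients constant up to a smoothing term. For SQG its symbol is
$$H(t,\theta,\xi)=\xi\big(W(t,\theta)\log|\xi|+U(t,\theta)\big).$$
The speed of a wave along the boundary grows like $\log|\xi|$. As $\xi$ increases, the rotation number of the wave crosses every large rational number, so the symbol itself has resonances at arbitrarily high frequencies. We therefore do not try to reduce the operator. The proof has four steps.

\medskip
\ding{202} \emph{Approximate solution.} The contour equation is solved up to an error $O(\eps^M)$, with $M$ arbitrary. On the modes $\pm1$, the linearized operator is then a small perturbation of the variational equation of the point vortices.

\medskip
\ding{203} \emph{Inversion of the truncated operator.} After truncation at the spatial frequency $K$ and elimination of the modes $\pm1$, the operator is self-adjoint and increasing in $\eps$. Hence its inverse is $O(K^6)$ for most $\eps$. Eigenvalue variation arguments of this kind are due to Bourgain \cite{Bou} and Berti and Bolle \cite{BB}.

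\medskip
\ding{204} \emph{Frequency barriers.} This is the main new step. The flow of $H$ has invariant tori at all large frequency scales. They come from Moser's twist theorem with $\theta$ as time variable, as in Arnold's work on adiabatic invariants \cite{Arn}. To each torus we attach a basis of WKB functions, in the spirit of the quasimodes of \cite{Laz}. In this basis the operator is banded and has a window without resonances. It follows that its inverse sends almost nothing across the torus.

\medskip
\ding{205} \emph{Iteration and measure of the Cantor set.} We solve a sequence of Galerkin problems, as in \cite{CW}. The barriers show that each solution is concentrated far below the truncation. This replaces the tame estimates of the usual Nash--Moser scheme.

\section{Motion of point vortices}

\subsection{The Green function}
We identify $\R^2$ with $\C$, so that $\nabla^\perp=\ii\nabla$, and we write $x\wedge y=(\ii x)\cdot y$. The stream function is $\psi=\int G(\cdot,y)\vartheta(y)dy$, where
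$$G(x,y)=\frac1{|x-y|}+\mathcal R(x,y).$$
The kernel $G$ is $4\pi$ times the Dirichlet Green function of the cylinder $\D\times\R$, evaluated at $(x,0)$ and $(y,0)$. Thus $\mathcal R$ is the restriction of a harmonic function, and it is symmetric and real analytic on $\D\times\D$. In the plane $\mathcal R=0$, and in the half-plane $\mathcal R=-|x-\bar y|^{-1}$. We set $G_{kk'}=G$ for $k\ne k'$ and $G_{kk}=\mathcal R$.

\subsection{Hamiltonian structure and periodic orbits}
A \emph{frame} is given by a function $\mathcal K$, possibly zero, such that $\nabla^\perp\mathcal K$ generates rigid motions of $\D$. In this frame $\psi$ is replaced by $\psi-\mathcal K$, and the point vortex system is
\begin{equation}\label{PV}
\Gamma_k\dot a_k=\ii\nabla_k\mathcal H(a),\qquad 
\mathcal H(a)=\frac12\sum_{k,k'}\Gamma_k\Gamma_{k'}G_{kk'}(a_k,a_{k'})-\sum_k\Gamma_k\mathcal K(a_k).
\end{equation}
A \emph{symmetry} is a vector field $Z$ generating rigid motions of $\D$ that leave $\mathcal H$ invariant. Let $a$ be a $T$-periodic solution of \eqref{PV} without collisions. With $\Gamma={\rm diag}(\Gamma_k)$, its variational equation is
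$$\mathbf Mb\triangleq\ii\Gamma\dot b+\nabla^2\mathcal H(a)b=0 .$$

\begin{definition}\label{def:nd}
The orbit $a$ is \emph{non-degenerate} if the $T$-periodic solutions of $\mathbf Mb=0$ are spanned by $\dot a$ and the vectors $Z(a)=(Z(a_k))_k$, where $Z$ runs over the symmetries.
\end{definition}

Multiplying $\Gamma$ and $\mathcal K$ by a constant, we may assume $T=2\pi$. Let $\T=\R/2\pi\Z$. The operator $\mathbf M$ is self-adjoint on $L^2(\T;\R^{2n})$ and has compact resolvent. We fix a basis $v_1,\dots,v_d$ of its kernel among the vectors of Definition \ref{def:nd}. On $\{v_i\}^\perp$ the operator $\mathbf M$ has a bounded inverse, which preserves smoothness.

\section{Main result}

\subsection{Desingularization of the vortices}
We look for patches $D_k(t)=c_k(t)+\eps O(r_k(t))$, where
$$O(r)=\{\ell e^{\ii\theta}:\ 0\le\ell<R(\theta)\},\qquad R=\sqrt{1+2r},\qquad \int_\T r\,d\theta=0 .$$
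Then $|O(r)|=\pi$. Put $z_k=R_ke^{\ii\theta}$ and $w_k=c_k+\eps z_k$. On $\partial D_k$ the relative stream function is
$$(\psi-\mathcal K)(w_k)=\frac{\Gamma_k}{\pi\eps}\mathcal S(r_k)+\Psi_k(w_k),$$
with
$$\mathcal S(r)(\theta)=\int_{O(r)}\frac{dy}{|z(\theta)-y|},\qquad
\Psi_k(x)=\sum_{k'}\frac{\Gamma_{k'}}\pi\int_{O(r_{k'})}G_{kk'}(x,c_{k'}+\eps y)dy-\mathcal K(x).$$
Let $\mathsf n_k=\partial_tw_k\wedge\partial_\theta w_k=\eps^2\partial_tr_k+\eps\,\partial_\theta(\dot c_k\wedge z_k)$. For every smooth function $\varphi(x)$,
\begin{equation}\label{weak}
\frac d{dt}\int_{D_k}\varphi-\int_{D_k}\nabla^\perp(\psi-\mathcal K)\cdot\nabla\varphi
=\int_\T\varphi(w_k)\Big(\mathsf n_k+\partial_\theta\big[(\psi-\mathcal K)(w_k)\big]\Big)d\theta .
\end{equation}
The expression in parentheses equals $\eps^2\Gamma_k^{-1}\partial_\theta\mathcal F_k$, where
\begin{equation}\label{F}
\mathcal F_k(c,r,\eps)\triangleq\Gamma_k\Big[\partial_\theta^{-1}\partial_tr_k+\frac{\Gamma_k}{\pi\eps^3}\mathcal S(r_k)+\frac1\eps\dot c_k\wedge z_k+\frac1{\eps^2}\Psi_k(w_k)\Big].
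\end{equation}
Here and below, $\mathcal F_k$ and its derivatives are taken with their $\theta$-average removed. By \eqref{weak}, the patches form a weak solution of \eqref{SQG} as soon as $\mathcal F=0$.

\subsection{General statement}
Theorem \ref{thm:intro} is a consequence of the following result.

\begin{theorem}\label{thm:main}
Let $a$ be a non-degenerate $2\pi$-periodic solution of \eqref{PV} and let $s\in\mathbb N$. There is $C>0$ such that, for all small $\eps_*>0$, there is a compact set $\mathscr C(\eps_*)\subset[\eps_*/2,\eps_*]$, whose complement in this interval has measure at most $\eps_*^5$, with the following property. For each $\eps\in\mathscr C(\eps_*)$, the equation $\mathcal F(c,r,\eps)=0$ has a solution with
$$\|c-a\|_{C^s(\T)}\le C\eps^2,\qquad \|r\|_{C^s(\T^2)}\le C\eps^3 .$$
\end{theorem}

\subsection{Center of mass and conservation laws}
For $b=(b_k)\in\C^n$ we write $\hat b=(b_k\cdot e^{\ii\theta})_k$. This identifies $\C^n$ with the spatial modes $\pm1$. Note that
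\begin{equation}\label{hat}
\partial_\theta\hat b=-\widehat{\ii b},\qquad \frac1\pi\int_\T e^{\ii\theta}\,\hat b_k\,d\theta=b_k .
\end{equation}

\begin{lemma}\label{lem:moment}
Let $\mathfrak m_k=\frac1\pi\int_{O(r_k)}y\,dy$. Then
\begin{equation}\label{moment}
\frac{\eps}{\pi\Gamma_k}\int_\T z_k\,\partial_\theta\mathcal F_k\,d\theta=\mathcal M_k\triangleq\dot c_k+\eps\dot{\mathfrak m}_k-\ii\Gamma_k^{-1}\nabla_k\mathcal H(c+\eps\mathfrak m)+\eps^2\mathcal E_k,
\end{equation}
where $\mathcal E_k$ is a smooth function of $(c(t),r(t),\eps)$, including at $\eps=0$.
\end{lemma}

\begin{proof}
Take $\varphi(x)=x$ in \eqref{weak} and divide by $\pi\eps^2$. The self-interaction vanishes, because $\nabla^\perp|x-y|^{-1}$ is antisymmetric. What remains is $\dot c_k+\eps\dot{\mathfrak m}_k-\frac1\pi\int_{O(r_k)}\nabla^\perp\Psi_k(c_k+\eps y)dy$. We conclude by a Taylor expansion about the centers of mass.
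\end{proof}

The next lemma allows us to disregard the kernel of $\mathbf M$.

\begin{lemma}\label{lem:noether}
Let $c=a+O(\eps)$ and $r=O(\eps)$ in $C^3$, with $\eps$ small. If $\mathcal F(c,r,\eps)=\sum_i\lambda_i\hat v_i$ for some $\lambda\in\R^d$, then $\lambda=0$.
\end{lemma}

\begin{proof}
Let $\mathscr E=\frac12\iint G\vartheta\vartheta-\int\mathcal K\vartheta$. If the boundaries move with normal flux $\zeta_k\,d\theta$, then $\mathscr E$ varies at the rate $\sum_k\frac{\Gamma_k}{\pi\eps^2}\int(\psi-\mathcal K)(w_k)\zeta_kd\theta$. Recall that $\eps^2\mathcal F_k=\Gamma_k[\partial_\theta^{-1}\mathsf n_k+(\psi-\mathcal K)(w_k)]$. We claim that
\begin{equation}\label{orth}
\sum_k\iint_{\T^2}\mathcal F_k\,\zeta_k\,d\theta\,dt=0
\end{equation}
for $\zeta_k=\mathsf n_k$, and for $\zeta_k=Z(w_k)\wedge\partial_\theta w_k$ when $Z=\nabla^\perp\mathcal Z$ is a symmetry.

In the first case, $\int\mathsf n_k\partial_\theta^{-1}\mathsf n_k\,d\theta=0$ and the other term gives $\int\frac{d\mathscr E}{dt}dt=0$. In the second case $\zeta_k=-\partial_\theta[\mathcal Z(w_k)]$, so the first term gives $\int\frac d{dt}(\int\mathcal Z\vartheta)dt=0$. The other term vanishes because the flow of $Z$ preserves $\mathscr E$. Indeed, this flow preserves $G$, and the invariance of $\mathcal H$ means that $Z\cdot\nabla\mathcal K$ is a constant whose product with $\sum\Gamma_k$ is zero.

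The function $\zeta$ associated with $v_j$ is $\eps\hat v_j+O(\eps^2)$. So \eqref{orth} is a linear system for $\lambda$ whose matrix, divided by $\eps$, is close to the Gram matrix of the $\hat v_i$. Hence $\lambda=0$.
\end{proof}

\section{Applications of Theorem \ref{thm:main}}\label{sec:appl}

\subsection{Leapfrogging}
\begin{proof}[Proof of Corollary \ref{cor:leap}]
By odd reflection, solutions in the half-plane are solutions in the plane. So we consider two vortices in the half-plane, with $\Gamma_1,\Gamma_2>0$. Let $X+\ii Y$ be their center of vorticity and let $p=a_1-a_2$. The symplectic form is a combination of $dX\wedge dY$ and $dp_1\wedge dp_2$, and $Y$ is conserved. With $\mathcal K=0$,
$$\mathcal H=\frac{\Gamma_1\Gamma_2}{|p|}-\frac{(\Gamma_1+\Gamma_2)^2}{4Y}+O\Big(\frac{|p|^2}{Y^3}\Big),$$
and the remainder is analytic. The leapfrogging motions form the maximal family of closed regular level curves in $p$ that issues from $p=0$.

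Let $I$ be the area enclosed by such a curve. There are action-angle variables, with actions proportional to $I$ and $Y$, in which $\mathcal H$ depends only on the actions. By homogeneity,
$$\mathcal H=Y^{-1}\mathfrak h(\sqrt I/Y),\qquad \mathfrak h(\varsigma)=c_1\varsigma^{-1}-c_2+O(\varsigma^2),\qquad c_1,c_2>0 .$$
The function $\mathfrak h$ is analytic on an interval $(0,\varsigma_*)$, and $\varsigma\mathfrak h$ is analytic at $0$. A frame translating along the boundary adds a multiple of $Y$ to $\mathcal H$. We choose it so that the angle conjugate to $Y$ is at rest, and the motion is then periodic.

In the variational equation the actions are constant and the angles drift at the rate $\nabla^2_{I,Y}\mathcal H\,(\delta I,\delta Y)$, up to constant factors. If this Hessian is invertible, the periodic solutions are therefore the shifts of the two angles. These are spanned by $\dot a$ and the horizontal translation. As $\varsigma\to0$, the determinant is equivalent to $-\frac32c_1c_2I^{-5/2}Y^{-3}$. By analyticity it vanishes only on a discrete subset of $(0,\varsigma_*)$, and Theorem \ref{thm:intro} applies elsewhere.
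\end{proof}

\subsection{A single vortex in a bounded domain}
\begin{proof}[Proof of Corollary \ref{cor:bounded}]
Here $\mathcal H=\frac12\Gamma^2\mathcal R(x,x)$ has one degree of freedom. A periodic orbit is non-degenerate as soon as the derivative of the period with respect to the energy is not zero.

Let $\mathsf d(x)$ be the distance to $\partial\D$. We compare $\D\times\R$ with the cylinders over an interior tangent disc and over the complement of an exterior tangent disc, and we dilate by $1/\mathsf d(x)$. As $\mathsf d(x)\to0$, the Green function converges to that of a half-space. The regular parts are harmonic, so their derivatives converge too. Thus
$$\mathcal R(x,x)=-\frac{1+o(1)}{2\mathsf d},\qquad \nabla[\mathcal R(x,x)]=\frac{\nabla\mathsf d+o(1)}{2\mathsf d^2}.$$
Near the outer boundary the level sets are therefore closed curves of bounded length, with period $O(\mathsf d^2)$. The period is an analytic function on a half-line of energies and tends to zero at infinity. It is not constant, so its critical points are isolated.
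\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Functional setting}
We denote by $\|\cdot\|$ the norm of $L^2(\T^2)$, and by $j$ the Fourier variable dual to $\theta$. The projections onto $|j|\le K$ and $|j|>K$ are $\Pi_K$ and $\Pi_{>K}$. We set
$$\mathcal X=\Big\{\rho\in L^2(\T^2)^n:\ \int_\T\rho\,d\theta=0,\ \ \rho\perp\hat v_1,\dots,\hat v_d\Big\},\qquad \mathcal X_K=\Pi_K\mathcal X .$$
Let $P$ be the orthogonal projection onto $\mathcal X$. On functions with zero average it changes only the modes $\pm1$. These spaces are complexified when needed. Constants may depend on the orbit and on the integers chosen below, but never on $\eps$ or $K$.

Let $\Lambda$ be the Fourier multiplier, on functions with zero average, with symbol
$$\Lambda_j=4\sum_{m=2}^{|j|}\frac1{2m-1}.$$
Thus $\Lambda_{\pm1}=0$, $\Lambda_j\ge\frac43$ for $|j|\ge2$, and $\Lambda_j\sim2\log|j|$. We put $\|h\|_*^2=\langle(1+\Lambda)h,h\rangle$.

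\begin{lemma}\label{lem:S}
The map $\mathcal S$ is holomorphic and bounded from a small ball of $C^3(\T)$ to $C^0(\T)$. On this ball, $\|\mathcal S(r)\|_{C^s}\le C_s(1+\|r\|_{C^{s+3}})$ and
\begin{equation}\label{dS}
d\mathcal S(r)h=\int_{-\pi}^{\pi}g(\theta,\eta)\frac{h(\theta+\eta)-h(\theta)}{2|\sin(\eta/2)|}d\eta+V(\theta)h(\theta),\qquad
g=\frac{2|\sin(\eta/2)|}{|z(\theta+\eta)-z(\theta)|}.
\end{equation}
The functions $g$ and $V$ depend on $r$ in the same way as $\mathcal S$, and $g=1$, $V=4$ at $r=0$. For real $r$ the operator $d\mathcal S(r)$ is symmetric. Moreover $d\mathcal S(0)=-\Lambda$ and
\begin{equation}\label{form}
|\langle d^2\mathcal S(r)[r',h],h'\rangle|\le C\|r'\|_{C^3}\|h\|_*\|h'\|_* .
\end{equation}
\end{lemma}

\begin{proof}
We have
$$g^{-2}=R(\theta)R(\theta+\eta)+\Big(\frac{R(\theta+\eta)-R(\theta)}{2\sin(\eta/2)}\Big)^2 .$$
This is close to $1$, periodic in $\eta$ and holomorphic in $r$. Since ${\rm div}(y/|y|)=1/|y|$,
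$$\mathcal S(r)=\int_{-\pi}^\pi g\,\frac{(z(\theta+\eta)-z(\theta))\wedge z'(\theta+\eta)}{2|\sin(\eta/2)|}d\eta .$$
The integrand is bounded, which gives the holomorphy. The $C^s$ estimate follows by differentiation under the integral and interpolation.

To compute $d\mathcal S$, regularize the kernel and vary both the domain and the point $z(\theta)$. In the limit one finds \eqref{dS}, with
$$V=\int_{-\pi}^\pi g\,\frac{1-R(\theta)^{-1}e^{\ii\theta}\wedge z'(\theta+\eta)}{2|\sin(\eta/2)|}d\eta .$$
The numerator vanishes at $\eta=0$. At $r=0$ we get $V=4$, and $\int\frac{1-\cos j\eta}{2|\sin(\eta/2)|}d\eta=\Lambda_j+4$. Finally, with $\delta_\eta h=h(\cdot+\eta)-h$,
$$\langle d\mathcal S(r)h,h'\rangle=-\frac12\iint g\,\frac{\delta_\eta h\,\delta_\eta h'}{2|\sin(\eta/2)|}\,d\eta\,d\theta+\int Vhh'\,d\theta .$$
Differentiating $g$ and $V$ with respect to $r$ gives \eqref{form}.
\end{proof}

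\subsection{Construction of an approximate solution}

\begin{lemma}\label{lem:app}
For every $M$ there are polynomials in $\eps$ with smooth coefficients, $c^\eps=a+O(\eps^2)$ and $r^\eps=O(\eps^3)$, such that in every $C^s$ norm
$$P\mathcal F(c^\eps,r^\eps,\eps)=O(\eps^M),\qquad \mathcal F(c^\eps,r^\eps,\eps)=O(\eps).$$
\end{lemma}

\begin{proof}
We solve $\mathcal F=\eps^{-1}\sum\lambda_i\hat v_i$ in formal power series. The unknowns are $c\in a+\{v_i\}^\perp$, $\lambda\in\R^d$, and $r$ with modes $|j|\ge2$ only. In view of \eqref{moment}, consider the system
\begin{equation}\label{formal}
\eps^3\Pi_{>1}\mathcal F=0,\qquad
\ii\Gamma_k\mathcal M_k-\sum_i\lambda_i\frac\ii\pi\int_\T z_k\,\partial_\theta\hat v_{i,k}\,d\theta=0 .
\end{equation}
It is smooth at $\eps=0$, where it has the solution $(r,c,\lambda)=(0,a,0)$. By \eqref{hat}, its differential at this point is
$$(h,b,\lambda)\longmapsto\Big(-\frac{\Gamma^2}\pi\Lambda h,\ \mathbf Mb-\sum_i\lambda_iv_i\Big).$$
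This is a bijection between the corresponding spaces of smooth functions. So the coefficients of the series are determined one after the other.

At $r=0$ the first equation has residual $O(\eps^3)$ for every $c$. At $(0,a,0)$ the second has residual $O(\eps^2)$. Hence $r=O(\eps^3)$ and $c-a,\lambda=O(\eps^2)$.

Truncate the series at a high order. By \eqref{formal} and \eqref{moment}, the function $\partial_\theta(\mathcal F-\eps^{-1}\sum\lambda_i\hat v_i)$ has its modes $|j|\ge2$, and its integral against $z$, of order $\eps^M$. Since $z=e^{\ii\theta}+O(\eps^3)$, so are its modes $\pm1$. Both estimates follow.
\end{proof}

From now on the centers $c=c^\eps$ are fixed, and $r=r^\eps+\rho$ with $\rho\in\mathcal X$. By Lemma \ref{lem:noether} it is enough to solve
\begin{equation}\label{scrF}
\mathscr F(\rho,\eps)\triangleq P\mathcal F(c^\eps,r^\eps+\rho,\eps)=P\big[\Gamma\partial_\theta^{-1}\partial_t\rho+\mathcal N(t,\rho(t),\eps)\big]=0 .
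\end{equation}
The map $\mathcal N$ acts at fixed time and is smooth in $t$. It is holomorphic in $(\rho,\eps)$ for $\|\rho\|_{C^3(\T)}$ and $|\eps|\neq0$ small. By Lemma \ref{lem:S},
\begin{equation}\label{tameN}
\|\mathcal N(t,\rho,\eps)\|_{C^s(\T)}\le C_s|\eps|^{-3}\big(1+\|\rho\|_{C^{s+3}(\T)}\big).
\end{equation}

\subsection{Asymptotic structure of the linearized operator}

\begin{proposition}\label{prop:struct}
Let $\rho=\rho(\eps)$ be real, with $\|\rho\|_{C^3}+\|\partial_\eps\rho\|_{C^3}\le\eps^5$. Then
$$d_r\mathcal F=\Gamma\partial_\theta^{-1}\partial_t-\frac{\Gamma^2}{\pi\eps^3}\Lambda+\mathcal B,$$
where $\mathcal B$ is symmetric, acts at fixed time, and satisfies
\begin{equation}\label{B}
|\langle\mathcal Bh,h'\rangle|+\eps|\langle(\partial_\eps\mathcal B)h,h'\rangle|\le C\|h\|_*\|h'\|_* .
\end{equation}
Moreover $\Pi_1d_r\mathcal F\,\hat b=\widehat{\mathbf M_\eps b}$, where $\mathbf M_\eps-\mathbf M$ is the multiplication by a matrix of size $O(\eps)$.
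\end{proposition}

\begin{proof}
Differentiating \eqref{F} gives
\begin{equation}\label{dF}
(d_r\mathcal F\,h)_k=\Gamma_k\Big[\partial_\theta^{-1}\partial_th_k+\frac{\Gamma_k}{\pi\eps^3}d\mathcal S(r_k)h_k+V_kh_k\Big]+\sum_{k'}\int_\T\mathsf K_{kk'}(\theta,\eta)h_{k'}(\eta)d\eta,
\end{equation}
with
$$V_k=\frac{(\ii\dot c_k+\nabla\Psi_k(w_k))\cdot e^{\ii\theta}}{\eps R_k},\qquad
\mathsf K_{kk'}=\frac{\Gamma_k\Gamma_{k'}}{\pi\eps^2}G_{kk'}\big(w_k(\theta),w_{k'}(\eta)\big).$$
The numerator of $V_k$ vanishes at $\eps=0$, by \eqref{PV}. Since all functions have zero average, we may subtract from $\mathsf K_{kk'}$ any function of $\theta$ alone or of $\eta$ alone. This removes the terms of order $\eps^{-2}$ and $\eps^{-1}$. Thus $V_k$ and $\mathsf K_{kk'}$ are smooth in $(r,\eps)$ up to $\eps=0$. As $r=O(\eps^3)$ and $\partial_\eps r=O(\eps^2)$, the estimate \eqref{B} follows from \eqref{form}.

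For the last assertion we may take $\rho=0$, because $\rho$ changes $\Pi_1\mathcal B\Pi_1$ by $O(\eps^2)$. Differentiate \eqref{moment} with respect to $r$ in the direction $\hat b$, with $b$ constant. We use $\Lambda\hat b=0$, $\mathcal F=O(\eps)$, $z=e^{\ii\theta}+O(\eps^3)$ and $d\mathfrak m[\hat b]=b+O(\eps^3)$, the last one in $C^1_t$. This gives
$$\frac\eps{\pi\Gamma_k}\int_\T e^{\ii\theta}\partial_\theta(\mathcal B\hat b)_kd\theta=-\ii\eps\Gamma_k^{-1}\big(\nabla^2\mathcal H(a)b\big)_k+O(\eps^2)|b| .$$
By \eqref{hat}, $\Pi_1\mathcal B\Pi_1$ is the matrix $\nabla^2\mathcal H(a)+O(\eps)$, while $\Gamma\partial_\theta^{-1}\partial_t$ acts on the modes $\pm1$ as $\ii\Gamma\partial_t$.
\end{proof}

\subsection{Invertibility of the truncated operator}
Let $L_K$ be the restriction of $\Pi_Kd_\rho\mathscr F(\rho,\eps)$ to $\mathcal X_K$. It is self-adjoint, and its domain consists of the functions that are $H^1$ in time.

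\begin{proposition}\label{prop:inv}
Let $I\subset[\eps_*/2,\eps_*]$ be a closed interval, with $\eps_*$ small, and let $K\ge\eps_*^{-4}$. Let $\rho(\eps)$ be analytic near $I$ and as in Proposition \ref{prop:struct}. Then, outside a subset of $I$ of measure at most $K^{-2}$,
\begin{equation}\label{good}
\|L_K^{-1}f\|\le K^6\|f\|,\qquad \|L_K^{-1}f\|_{H^1_tL^2_\theta}\le K^8\|f\| .
\end{equation}
\end{proposition}

\begin{proof}
Write $L_K$ in blocks, according to the modes $|j|=1$ and $2\le|j|\le K$. The first diagonal block $L_{11}$ is the compression of $\mathbf M_\eps$ to $\{v_i\}^\perp$. So its inverse is bounded uniformly in $\eps$, and $\partial_\eps L_{11}^{-1}=O(\eps^{-1})$. The Schur complement is
$$L^\sharp=\Gamma\partial_\theta^{-1}\partial_t+\mathcal V(\eps),\qquad 
\mathcal V=-\frac{\Gamma^2}{\pi\eps^3}\Lambda+\mathcal B_{22}-\mathcal B_{21}L_{11}^{-1}\mathcal B_{12}.$$
The operator $\mathcal V$ is bounded, self-adjoint and analytic in $\eps$. By \eqref{B}, and since $\Lambda_j\ge\frac43$ for $|j|\ge2$,
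$$\|\mathcal V\|\le C\eps^{-3}\log K,\qquad c\,\eps^{-4}\le\partial_\eps\mathcal V\le C\eps^{-4}\log K .$$

The operator $\Gamma\partial_\theta^{-1}\partial_t$ has compact resolvent on these modes, with eigenvalues $\Gamma_kl/j$, $l\in\Z$. Therefore the spectrum of $L^\sharp$ consists of analytic branches \cite[Theorem VII.3.9]{Kato}, whose slopes obey the bounds on $\partial_\eps\mathcal V$. A branch that meets $[-1,1]$ somewhere on $I$ is $O(\eps_*^{-3}\log K)$ on all of $I$. Comparing with the eigenvalues $\Gamma_kl/j$, we see that there are at most $C\eps_*^{-3}K^2\log K$ such branches. Each of them lies in $[-K^{-5},K^{-5}]$ on a set of measure at most $C\eps_*^4K^{-5}$. The union of these sets has measure at most $K^{-2}$.

Outside this union, $\|L_K^{-1}\|\le CK^5\log K\le K^6$. The bound on the time derivative then follows from the equation.
\end{proof}

\subsection{Invariant tori of the symbol}\label{sec:tori}
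The aim of this subsection and the next is to show that $L_K^{-1}$ almost does not increase frequencies. We fix $\eps$ small, a large integer $\chi$, a number $\sigma\in(0,\frac12]$, and
$$N=K^{6/\chi}\ge\eps^{-3},\qquad K^{1/4}\le Q\le K^{1/2}.$$
Let $s_*$ be as in Theorem \ref{thm:twist} and let $s_0\ge s_*+6$. We assume that $\rho$ is real and that
\begin{equation}\label{hyp}
\|\rho\|_{C^{s_0}}\le\eps^5,\qquad \|\rho\|_{C^s}\le C_sN^s\quad\text{for all }s .
\end{equation}

We use the following terminology.
\begin{itemize}
\item A function is \emph{moderate} if its $C^s$ norm is at most $C_sN^{C(1+s)}$ for every $s$, with a universal exponent $C$. For instance $\eps^{-3}$ and $\log K$ are moderate.
\item A quantity is \emph{negligible} if it is $O(K^{-p})$ for every $p$.
\item The symbol $o(1)$ denotes a quantity that tends to zero with $\eps$, uniformly in $K$, $Q$ and $\rho$.
\end{itemize}
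Only finitely many universal exponents occur. We fix $\chi\ge20$ so large that all the corresponding powers $N^C$ are at most $Q^{1/100}$.

Fix an index $k$. According to \eqref{dF}, the main part of $\Gamma_k^{-1}\partial_\theta(d_r\mathcal F\,h)_k$ is $\mathcal Lh_k$, where
$$\mathcal L=\partial_t+\partial_\theta\mathcal G,\qquad \mathcal G=\frac{\Gamma_k}{\pi\eps^3}d\mathcal S(r_k)+V_k .$$
By Lemma \ref{lem:wkb}, the symbol of $\mathcal G$ for $\xi>0$ is $\g=W\log\xi+U$, with
\begin{equation}\label{WU}
W=\mu(1+w),\qquad U=\mu(u_0+u),\qquad \mu=-\frac{2\Gamma_k}{\pi\eps^3}.
\end{equation}
Here $u_0$ is a constant, and $w,u$ are moderate functions of $(t,\theta)$ that are $O(\eps^3)$ in $C^{s_*+2}$. We set $H(t,\theta,\xi)=\xi\,\g$. The letters $w,u$ keep this meaning until the end of the subsection.

\begin{proposition}\label{prop:torus}
There are numbers $\kappa,E,\Omega$ and functions $\phi,\beta$ of $(t,\theta)$ with the following properties.
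\begin{enumerate}
\item $Q^{1+\sigma/4}\le\kappa\le Q^{1+3\sigma/4}$, and ${\rm dist}(j\Omega,\Z)\ge N^{-3}|j|^{-1}$ for all integers $j\ne0$.
\item The functions $\phi/\kappa-\theta$ and $\beta-\theta$ are $2\pi$-periodic in both variables and moderate. Their $\theta$-derivatives are $o(1)$.
\item With $\xi=\partial_\theta\phi$,
\begin{equation}\label{eik}
\partial_t\phi+H(t,\theta,\xi)=E,\qquad \partial_t\beta+H_\xi(t,\theta,\xi)\,\partial_\theta\beta=\Omega .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Reversing time if necessary, we assume $\mu>0$. Let $\gamma=(\sqrt5-1)/2$. Choose an integer $q$ such that
$$\Omega\triangleq q/\gamma=\mu\ell,\qquad \ell=(1+\tfrac\sigma2)\log Q+O(1).$$
The number $1/\gamma$ is badly approximable and $q\le N^2$. This gives the Diophantine bound on $\Omega$.

\emph{Step 1: a twist map.} Consider Hamilton's equations $\dot\theta=H_\xi$, $\dot\xi=-H_\theta$, along which $\dot H=H_t$. Put $p=\log\xi$ and replace $\xi$ by the variable
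$$y=\ell^{-1}\log(H/\mu)=\ell^{-1}\Big[p+\log\big((1+w)p+u_0+u\big)\Big]\in[\tfrac12,2].$$
Then $p/\ell=y+o(1)$ in $C^{s_*+1}$, and $H_\xi>0$. With $\theta$ as independent variable,
\begin{equation}\label{ODE}
\begin{aligned}
\frac{dt}{d\theta}&=\frac1{\mu\big((1+w)(p+1)+u_0+u\big)}=\frac1\Omega\Big(\frac1y+o(1)\Big),\\
\frac{dy}{d\theta}&=\frac1\ell\,\frac{w_tp+u_t}{(1+w)p+u_0+u}\,\frac{dt}{d\theta}=\frac{o(1)}\Omega .
\end{aligned}
\end{equation}
The remainders are small in $C^{s_*}$ and moderate.

Let $\Theta$ be the flow map of \eqref{ODE} from $\theta=0$ to $\theta=2\pi$. Since $2\pi q=2\pi\gamma\Omega$, its iterate satisfies
$$\Theta^q(t,y)=(t+2\pi\gamma/y,\ y)+o(1)\quad\text{in }C^{s_*}.$$
It is moderate, being the flow, for a bounded time, of a moderate vector field with bounded first derivatives in $(t,y)$. In the variables $(t,H)$ the system \eqref{ODE} is Hamiltonian, with Hamiltonian $\xi(t,H,\theta)$. Hence $\Theta$ and $\Theta^q$ preserve $\oint H\,dt$, and every essential curve meets its image under each of them.

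\emph{Step 2: the torus.} Theorem \ref{thm:twist} gives a curve $\Upsilon(\tau)=(\tau,1)+\upsilon(\tau)$, with $\upsilon$ moderate and $o(1)$ in $C^1$, such that $\Theta^q\Upsilon(\tau)=\Upsilon(\tau+2\pi\gamma)$. Its image under $\Theta$ is also invariant under $\Theta^q$, and meets it. Since the orbits of $\Theta^q$ are dense in both curves, the two curves coincide. The map induced by $\Theta$ on the variable $\tau$ commutes with an irrational rotation, so it is a rotation. Its angle is $2\pi\gamma/q=2\pi/\Omega$.

Let $(t,y)(\tau,\theta)$ be the value at $\theta$ of the solution of \eqref{ODE} equal to $\Upsilon(\tau-\theta/\Omega)$ at $0$. Then $t-\tau$ and $y$ are $2\pi$-periodic in both variables and moderate. Moreover $\partial_\tau t=1+o(1)$ and $\partial_\tau y=o(1)$. We can thus express $\tau$, $y$ and $\xi$ as functions of $(t,\theta)$. Along the orbits, $d\tau/d\theta=1/\Omega$.

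\emph{Step 3: the phases.} The graph of $\xi(t,\theta)$ is invariant, which means $\partial_t\xi+\partial_\theta[H(t,\theta,\xi)]=0$. So the $\theta$-average $\kappa$ of $\xi$ is constant. If $E$ is the average of $H(t,\theta,\xi)$ on $\T^2$, the first equation in \eqref{eik} has a solution with $\partial_\theta\phi=\xi$ and $\phi-\kappa\theta$ periodic. At fixed $t$,
$$\partial_\theta y=\frac{dy}{d\theta}-\frac{dt}{d\theta}\,\partial_ty=\frac{o(1)}\Omega .$$
The definition of $y$ then gives $\partial_\theta p=o(1)$. Hence $\xi/\kappa=1+o(1)$ and $\log\kappa=\ell(1+o(1))$, which locates $\kappa$. Since $p$ is moderate, so are $\xi/\kappa$ and $\phi/\kappa-\theta$.

Finally let $\beta=\theta+\Omega(t-\tau)$. Along the orbits $d\beta/dt=\Omega$, which is the second equation in \eqref{eik}. As $\partial_t\beta=\Omega(1-\partial_t\tau)$, we get $\partial_\theta\beta=\Omega\,\partial_t\tau/H_\xi=1+o(1)$.
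\end{proof}

\subsection{Frequency localization of the inverse}
For $m\in\Z$, define the $2\pi$-periodic functions
$$e_m=\A\,e^{\ii\phi_m},\qquad e_m^*=\frac{\partial_\theta\beta}{2\pi\A}\,e^{\ii\phi_m},\qquad\text{where}\quad
\phi_m=\phi+(m-\kappa)\beta,\quad \A=\Big(\frac{\xi\,\partial_\theta\beta}\kappa\Big)^{\frac12}.$$
For each $t$ they are dual Riesz bases of $L^2(\T)$, with uniform bounds, because they come from the Fourier basis in the variable $\beta$. If $h=\sum h_m(t)e_m$, then
$$(\mathcal Lh)_m=\dot h_m+\sum_{m'}\mathcal L_{mm'}(t)h_{m'},\qquad \mathcal L_{mm'}=\langle\mathcal Le_{m'},e_m^*\rangle_{L^2_\theta}.$$
We set $J=Q^{1/10}$ and $J_1=Q^{1/20}$.

\begin{lemma}\label{lem:matrix}
The following estimates hold uniformly in time.
\begin{enumerate}
\item If $m\ne m'$ and $\max(m,m')\ge\kappa/2$, then for every $s$
$$|\mathcal L_{mm'}|\le C_s\max(m,m')^2N^{C(1+s)}|m-m'|^{-s}.$$
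\item If $|m'-\kappa|\le3J$, then $\big|\mathcal L_{mm'}-\ii\big(E+(m'-\kappa)\Omega\big)\delta_{mm'}\big|\le Q^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof a prime on a function denotes $\partial_\theta$. For $m\ge\kappa/2$ the function $\phi_m'/m=1+o(1)$ is moderate, so Lemma \ref{lem:wkb} applies. It gives
\begin{equation}\label{Lem}
e^{-\ii\phi_m}\mathcal Le_m=\ii\big(\partial_t\phi_m+H(\phi_m')\big)\A+\mathcal T(\phi_m')+m^{-1}(\text{moderate}),
\end{equation}
where, with $\g$ evaluated at the function $\zeta$,
$$\mathcal T(\zeta)=\partial_t\A+(\g+W)\A'+\Big(\g'+\frac{W'}2-\frac{W\zeta'}{2\zeta}\Big)\A .$$

{\bf 1.} By \eqref{Lem}, $\mathcal Le_m$ is $m^2e_m$ times a moderate function. The entries of column $m$ are $m^2$ times the Fourier coefficients of that function in the variable $\beta$, which gives the bound when the column index is at least $\kappa/2$. The pairing $\langle e_{m'},e^*_m\rangle$ does not depend on $t$, so $\mathcal L_{mm'}=\langle e_{m'},\mathcal L^*e_m^*\rangle$ with $\mathcal L^*=-\partial_t-\mathcal G\partial_\theta$. Lemma \ref{lem:wkb} applies to $\mathcal L^*e_m^*$ as well, and gives the bound for the rows.

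{\bf 2.} Let $D=\partial_t+(\g+W)\partial_\theta$, with $\g$ evaluated at $\xi$; note that $H_\xi=\g+W$. Differentiating \eqref{eik} in $\theta$, we find
$$D\log\xi=\frac{W\xi'}\xi-\g',\qquad D\log\beta'=-\g'-W' .$$
The half-sum of these identities is $\mathcal T(\xi)=0$. Now let $|m-\kappa|\le3J$, and expand \eqref{Lem} around $\xi$ using $\phi_m'=\xi+(m-\kappa)\beta'$. Since $H_{\xi\xi}=W/\xi$, equations \eqref{eik} give
$$\mathcal Le_m=\Big[\ii\big(E+(m-\kappa)\Omega\big)+O\big(J^2N^C\kappa^{-1}\big)\Big]e_m .$$
The error is at most $Q^{-3/4}$, and the claim follows.
\end{proof}

We can now prove the key estimate.

\begin{proposition}\label{prop:barrier}
Assume \eqref{hyp} and \eqref{good}, with $\eps$ small. For every $p$ and all $f\in\mathcal X_K$,
$$\|\Pi_{>Q^{1+\sigma}}L_K^{-1}f\|\le K^9\|\Pi_{>Q}f\|+C_pK^{-p}\|f\| .$$
\end{proposition}

\begin{proof}
Normalize $\|f\|=1$. Put $\mathfrak e=\|\Pi_{>Q}f\|$, fix $k$, and let $h$ be the $k$-th component of $L_K^{-1}f$. We write ``neg'' for negligible quantities. By \eqref{dF},
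\begin{equation}\label{scalar}
\mathcal Lh=\Gamma_k^{-1}\partial_\theta f_k+f^{\rm low}+f^{\rm high}.
\end{equation}
The term $f^{\rm high}$ comes from the truncation and has frequencies $|j|>K$. The term $f^{\rm low}$ comes from $P$ and from the moderate kernels $\mathsf K_{kk'}$, so $\Pi_{>Q}f^{\rm low}$ is negligible. Both are polynomially bounded in $K$.

\emph{Step 1: a window without resonance.} Call $m$ resonant if ${\rm dist}(E+(m-\kappa)\Omega,\Z)<J^{-2}$. By the Diophantine bound on $\Omega$, at most one integer in $[\kappa-2J,\kappa+2J]$ is resonant. So this range contains an interval $\mathcal I$ of length $J$ without resonance.

Let $m\in\mathcal I$. By non-stationary phase, $e_m^*$ is negligible outside the frequencies $[\kappa/3,3\kappa]\subset(Q,K)$. Hence \eqref{scalar} gives $\|(\mathcal Lh)_m\|_{L^2_t}\le CK\mathfrak e+{\rm neg}$. The operator $\partial_t+\ii(E+(m-\kappa)\Omega)$ has an inverse of norm at most $J^2$ on periodic functions. By Lemma \ref{lem:matrix}, the entries with $|m-m'|>J_1$ have a negligible sum, and
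$$\|h_m\|_{L^2_t}\le CJ^2K\mathfrak e+3J^2J_1Q^{-1/2}\max_{|m'-m|\le J_1}\|h_{m'}\|_{L^2_t}+{\rm neg}.$$
The factor in front of the maximum is $3Q^{-1/4}$. Let $m_0$ be an integer at the middle of $\mathcal I$. Since $J/J_1$ is large, we can iterate this inequality any fixed number of times, starting near $m_0$, without leaving $\mathcal I$. We obtain
\begin{equation}\label{window}
\|h_m\|_{L^2_t}\le CJ^2K\mathfrak e+{\rm neg}\qquad\text{for }|m-m_0|\le J_1 .
\end{equation}

\emph{Step 2: cutting at the window.} Let $\mathcal Ph=\sum_{m\ge m_0}h_me_m$. The commutator $[\mathcal L,\mathcal P]$ has entries $\pm\mathcal L_{mm'}$, with $m$ and $m'$ on opposite sides of $m_0$. By Lemma \ref{lem:matrix}, those with $|m-m'|>J_1$ form a negligible operator. The others are at most $Q^{-1/2}$, and act only on the components in \eqref{window}. Therefore
\begin{equation}\label{comm}
\|[\mathcal L,\mathcal P]h\|\le CK\mathfrak e+{\rm neg}.
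\end{equation}

We next compare $\mathcal P$ with the Fourier projections. If $m\ge m_0$ and $j\le\kappa/3$, then $\partial_\theta(\phi_m-j\theta)\ge\frac14(m+|j|)$. If $m<m_0$ and $j\ge3\kappa$, then $\partial_\theta(j\theta-\phi_m)\ge\frac14(j+|m-\kappa|)$. By non-stationary phase, the following operators are therefore negligible between any two Sobolev spaces in $\theta$:
\begin{itemize}
\item the products, in either order, of $\mathcal P$ with the projection onto $j\le\kappa/3$;
\item the products, in either order, of $1-\mathcal P$ with the projection onto $j\ge3\kappa$.
\end{itemize}
In particular $\mathcal Pf^{\rm low}$ and $\Pi_K\mathcal Pf^{\rm high}$ are negligible. So \eqref{scalar} and \eqref{comm} give
\begin{equation}\label{LPh}
\|\Pi_K\mathcal L\mathcal Ph\|\le CK\mathfrak e+{\rm neg}.
\end{equation}

\emph{Step 3: conclusion.} Let $h^+\in\mathcal X_K$ have $k$-th component $(\Pi_K-\Pi_Q)\mathcal Ph$ and all other components zero. By Step 2, this component differs negligibly from $\mathcal Ph$, and it is negligible at the frequencies $j\le\kappa/3$. Note that $\kappa/3\ge2Q$. The operator $\mathcal G$ and the kernels $\mathsf K_{kk'}$ have moderate coefficients, so $\Pi_Q\mathcal Gh^+_k$ and the kernel terms are negligible. Also $\partial_t$ commutes with the Fourier projections. Up to a negligible error, the only component of $L_Kh^+$ is thus
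$$\Gamma_k\partial_\theta^{-1}(\Pi_K-\Pi_Q)\mathcal L\mathcal Ph .$$
By \eqref{LPh} and \eqref{good}, $\|h^+\|\le CK^7\mathfrak e+{\rm neg}$.

On the frequencies $j>Q^{1+\sigma}\ge3\kappa$, the functions $h$ and $h^+_k$ agree up to a negligible error. The operator $L_K$ is real, so the negative frequencies are treated by applying this to $\bar f$. Summing over $k$ ends the proof.
\end{proof}

\subsection{Construction of solutions and Cantor set measure}
Let $s$ be as in Theorem \ref{thm:main}. We take $s_0=\max(s,s_*+6)$ and $\chi$ as in Section \ref{sec:tori}. Then we choose, in this order,
$$B=12s_0+80,\qquad A=\chi(B+9),\qquad (1+\sigma)^{2A}=2,\qquad M=4A+1,$$
and finally $\eps_*$ small. The truncations are
$$K_0=\eps_*^{-4},\qquad K_{\nu+1}=K_\nu^\chi .$$

\begin{proposition}\label{prop:scheme}
For every $\nu\ge0$ there is a finite family $\mathscr I_\nu$ of closed intervals with disjoint interiors and lengths in $[\frac12K_\nu^{-20},K_\nu^{-20}]$. The family $\mathscr I_0$ is a subdivision of $[\eps_*/2,\eps_*]$. Each interval of $\mathscr I_{\nu+1}$ lies in one of $\mathscr I_\nu$, and the total length lost at this step is at most $\eps_*K_{\nu+1}^{-1}$.

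For each $I\in\mathscr I_\nu$ there is a map $\eps\mapsto\rho_\nu(\eps)\in\mathcal X_{K_\nu}$, holomorphic on the complex $2K_\nu^{-20}$-neighborhood of $I$ and real for real $\eps$. One has $\rho_0=0$ and, on this neighborhood,
\begin{itemize}
\item[$(\mathcal P1)_\nu$] $\|\mathscr F(\rho_\nu,\eps)\|\le K_\nu^{-A}$;
\item[$(\mathcal P2)_\nu$] $\|\rho_\nu\|_{C^{s'}}\le C_{s'}K_\nu^{6s'}$ for all $s'$, with $C_{s'}$ independent of $\nu$;
\item[$(\mathcal P3)_\nu$] $\|\rho_\nu-\rho_{\nu-1}\|_{C^{s_0}}\le K_\nu^{-22}$ if $\nu\ge1$.
\end{itemize}
\end{proposition}

\begin{proof}
For $\nu=0$ this is Lemma \ref{lem:app}, whose bounds hold for complex $\eps$ by holomorphy. Assume the statement up to order $\nu$, and write $K=K_{\nu+1}$. By $(\mathcal P3)$ and Cauchy's estimate, on the $K_\nu^{-20}$-neighborhood of $I\in\mathscr I_\nu$,
\begin{equation}\label{small}
\|\rho_\nu\|_{C^{s_0}}+\|\partial_\eps\rho_\nu\|_{C^{s_0}}\le\eps_*^6 .
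\end{equation}

\emph{Step 1: choice of the intervals.} Divide each $I\in\mathscr I_\nu$ into equal intervals of the required length. Keep those containing a point $\eps_0$ at which \eqref{good} holds for $\rho=\rho_\nu(\eps_0)$. There are at most $\eps_*K_\nu^{20}$ intervals in $\mathscr I_\nu$. By Proposition \ref{prop:inv}, the discarded length is at most $\eps_*K_\nu^{20}K^{-2}\le\eps_*K^{-1}$.

From now on $L_K$ is frozen at $(\rho_\nu(\eps_0),\eps_0)$, and $\eps$ is complex with $|\eps-\eps_0|\le3K^{-20}$. The hypothesis \eqref{hyp} holds at $\eps_0$, with $N=K_\nu^6=K^{6/\chi}$.

\emph{Step 2: the Galerkin problem.} We look for $\rho_{\nu+1}=\rho_\nu+h$, with $h\in\mathcal X_K$ and $\Pi_K\mathscr F(\rho_{\nu+1},\eps)=0$. This reads
\begin{equation}\label{fix}
h=-L_K^{-1}\Pi_K\big[\mathscr F(\rho_\nu,\eps)+\mathcal Q(h)\big],
\end{equation}
where
$$\mathcal Q(h)=P\big[\mathcal N(\rho_\nu(\eps)+h,\eps)-\mathcal N(\rho_\nu(\eps),\eps)-d_\rho\mathcal N(\rho_\nu(\eps_0),\eps_0)h\big].$$
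By \eqref{tameN} and Cauchy's estimate, the second derivatives of $\mathcal N$ that occur are $O(\eps_*^{-4})=O(K)$, from $C^3(\T)$ to $C^0(\T)$. On $\mathcal X_K$ we have $\|h\|_{C^3_\theta}\le CK^4\|h\|_{L^2_\theta}$. Together with \eqref{small}, this gives
\begin{equation}\label{Lip}
\|\mathcal Q(h)-\mathcal Q(h')\|\le K^{-14}\|h-h'\|\qquad\text{on the ball }\|h\|_{H^1_tL^2_\theta}\le K^{-30}.
\end{equation}
By \eqref{good} and $(\mathcal P1)_\nu$, the right-hand side of \eqref{fix} is a contraction of this ball. Its fixed point is holomorphic in $\eps$, real for real $\eps$, and satisfies
\begin{equation}\label{hsmall}
\|h\|_{H^1_tL^2_\theta}\le2K^8K_\nu^{-A}\le K^{-B}.
\end{equation}

\emph{Step 3: proof of $(\mathcal P2)$ and $(\mathcal P3)$.} The Galerkin equation is the ODE
$$\partial_t\rho_{\nu+1}=\Gamma^{-1}\partial_\theta\Big[\sum_i\lambda_i\hat v_i-\Pi_K\mathcal N(t,\rho_{\nu+1},\eps)\Big].$$
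Testing against the $\hat v_i$ shows that $\lambda_i=O(\eps_*^{-3})$. On a fixed small ball of $C^3(\T)$, the right-hand side and each of its derivatives in $(t,\rho)$ are $O(K^6)$ in $C^3(\T)$. Hence each time derivative of $\rho_{\nu+1}$ costs a factor $O(K^6)$, while each space derivative costs $O(K)$. This is $(\mathcal P2)_{\nu+1}$. By interpolation with \eqref{hsmall},
$$\|h\|_{C^{s_0}}\le C\|h\|^{\frac12}\|h\|_{H^{2s_0+4}}^{\frac12}\le CK^{-\frac B2+6s_0+12}\le K^{-22}.$$

\emph{Step 4: proof of $(\mathcal P1)$.} Let $\mathfrak t(Q)=\|\Pi_{>Q}h\|$ for $K^{1/4}\le Q\le K^{1/2}$. The functions $\rho_\nu$ and $\Pi_Qh$ have frequencies at most $Q$, and are small in $C^3_\theta$. By Bernstein's inequality and \eqref{tameN}, the functions $\mathscr F(\rho_\nu,\eps)$ and $\mathcal Q(\Pi_Qh)$ are negligible at the frequencies $|j|>Q^{1+\sigma}$. So \eqref{Lip} gives
\begin{equation}\label{tail}
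\big\|\Pi_{>Q^{1+\sigma}}\big[\mathscr F(\rho_\nu,\eps)+\mathcal Q(h)\big]\big\|\le K^{-14}\mathfrak t(Q)+{\rm neg}.
\end{equation}
Applying Proposition \ref{prop:barrier} to \eqref{fix}, at the scale $Q^{1+\sigma}$, we get
$$\mathfrak t\big(Q^{(1+\sigma)^2}\big)\le K^{-5}\mathfrak t(Q)+{\rm neg}\qquad\text{as long as }Q^{1+\sigma}\le K^{1/2}.$$
Starting from $Q=K^{1/4}$, we reach $K^{1/2}$ in $A$ steps. Thus $\mathfrak t(K^{1/2})\le K^{-5A}+{\rm neg}$.

Finally, $\mathscr F(\rho_{\nu+1},\eps)=\Pi_{>K}\mathcal N(\rho_\nu+h,\eps)$. Replacing $h$ by $\Pi_{K^{1/2}}h$ changes this by at most $CK^5\mathfrak t(K^{1/2})$, and makes it negligible, as above. Hence $\|\mathscr F(\rho_{\nu+1},\eps)\|\le K^{-A}$, which closes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathscr C(\eps_*)=\bigcap_\nu\bigcup_{I\in\mathscr I_\nu}I$. Its complement in $[\eps_*/2,\eps_*]$ has measure at most $\eps_*\sum_{\nu\ge1}K_\nu^{-1}\le\eps_*^5$. Each $\eps\in\mathscr C(\eps_*)$ belongs to a nested sequence of intervals $I_\nu\in\mathscr I_\nu$. By $(\mathcal P3)$, the corresponding functions $\rho_\nu(\eps)$ converge in $C^{s_0}(\T^2)$ to a real function $\rho$ with $\|\rho\|_{C^{s_0}}\le\eps^5$. By $(\mathcal P1)$, $\mathscr F(\rho,\eps)=0$. This means that $\mathcal F(c^\eps,r^\eps+\rho,\eps)$ is a combination of the $\hat v_i$, and Lemma \ref{lem:noether} shows that it is zero. The estimates follow from Lemma \ref{lem:app}.
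\end{proof}

Theorem \ref{thm:intro} follows by taking the union of the sets $\mathscr C(\eps_*)$ over small dyadic values of $\eps_*$.

\appendix
\section{Invariant curves and oscillatory integrals}

We use Moser's twist theorem \cite{Mos}, with estimates that are linear in the high norms of the map. This form follows from R\"ussmann's translated curve theorem \cite{Rus}, whose solution is a smooth tame function of the map; see \cite{Bost}, based on \cite{Ham}. The intersection property forces the translation to vanish.

\begin{theorem}\label{thm:twist}
Let $\gamma=(\sqrt5-1)/2$ and $\Phi_0(t,y)=(t+2\pi\gamma/y,y)$. There are $s_*\in\mathbb N$ and $\delta_*>0$ with the following property. Let $\Phi:\T\times[\frac34,\frac54]\to\T\times\R$ be a smooth embedding with $\|\Phi-\Phi_0\|_{C^{s_*}}\le\delta_*$, such that every essential curve meets its image. Then there is a smooth curve $\Upsilon(\tau)=(\tau,1)+\upsilon(\tau)$, with $\upsilon$ periodic, such that $\Phi(\Upsilon(\tau))=\Upsilon(\tau+2\pi\gamma)$ and
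$$\|\upsilon\|_{C^1}\le C\|\Phi-\Phi_0\|_{C^{s_*}},\qquad \|\upsilon\|_{C^s}\le C_s\big(1+\|\Phi-\Phi_0\|_{C^{s+s_*}}\big)\quad\text{for all }s .$$
\end{theorem}

The last lemma describes the action of $\mathcal G$ on oscillating functions. The setting is that of Section \ref{sec:tori}, and primes denote $\partial_\theta$.

\begin{lemma}\label{lem:wkb}
There are real functions $W,U$ as in \eqref{WU} with the following property. Let $m\ge Q$, let $e^{\ii\phi}$ be periodic in $\theta$, and assume that $\varpi=\phi'/m$ is moderate with values in $[\frac12,2]$. Then, for every moderate periodic function $\A$,
$$e^{-\ii\phi}\mathcal G(\A e^{\ii\phi})=(W\log\phi'+U)\A-\ii\Big[\frac W{\phi'}\A'+\frac12\Big(\frac W{\phi'}\Big)'\A\Big]+m^{-2}(\text{moderate}).$$
\end{lemma}

\begin{proof}
By \eqref{dS}, $\mathcal G$ is the sum of a multiplication operator and of
$$h\longmapsto\int_{-\pi}^\pi\mathsf k(\theta,\eta)\frac{h(\theta+\eta)-h(\theta)}{|\eta|}d\eta,\qquad \mathsf k=\frac{\Gamma_k}{\pi\eps^3}\,\frac{|\eta|\,g(\theta,\eta)}{2|\sin(\eta/2)|}.$$
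Set $W=-2\mathsf k(\cdot,0)=\mu/|z_k'|$. The symmetry $\mathsf k(\theta,\eta)=\mathsf k(\theta+\eta,-\eta)$ gives $\partial_\eta\mathsf k(\cdot,0)=-W'/4$.

Let $\zeta$ be an even cutoff, supported in $|\eta|<1$ and equal to $1$ near $0$. The contribution of $(1-\zeta)h(\theta+\eta)$ has a smooth periodic kernel. By non-stationary phase it belongs to the remainder. For a function $\mathsf a$ with compact support, write
$${\rm f.p.}\int\frac{\mathsf a(x)}{|x|}dx=\lim_{\delta\to0}\Big(\int_{|x|>\delta}\frac{\mathsf a(x)}{|x|}dx+2\mathsf a(0)\log\delta\Big).$$
Up to a multiple of $\A$ that does not depend on $\phi$, it remains to expand
$${\rm f.p.}\int\zeta(\eta)\,\mathsf k(\theta,\eta)\,\A(\theta+\eta)\,e^{\ii(\phi(\theta+\eta)-\phi(\theta))}\frac{d\eta}{|\eta|}.$$
With the change of variable $x=(\phi(\theta+\eta)-\phi(\theta))/m$, this equals
$${\rm f.p.}\int\mathsf a(\theta,x)\frac{e^{\ii mx}}{|x|}dx-2\mathsf a(\theta,0)\log\varpi,\qquad 
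\mathsf a=\zeta\,\mathsf k\,\A(\theta+\eta)\,\frac x\eta\,\frac{\partial\eta}{\partial x}.$$
The amplitude $\mathsf a$ is moderate and supported in $|x|\le2$. Since $\frac x\eta\frac{\partial\eta}{\partial x}=1-\frac{\varpi'}{2\varpi^2}x+O(x^2)$,
$$\mathsf a(\theta,0)=-\frac12W\A,\qquad \partial_x\mathsf a(\theta,0)=-\frac12\Big[\frac W\varpi\A'+\frac12\Big(\frac W\varpi\Big)'\A\Big].$$
Now use the classical expansion, in which $\gamma_E$ is Euler's constant,
$${\rm f.p.}\int\mathsf a(x)\frac{e^{\ii mx}}{|x|}dx=-2(\log m+\gamma_E)\,\mathsf a(0)+\frac{2\ii}m\,\partial_x\mathsf a(0)+O\big(m^{-2}\|\mathsf a\|_{C^4}\big).$$
It is linear in $\mathsf a$, so it may be differentiated in $(t,\theta)$. This proves the formula.

The function $U$ collects the multiples of $\A$ that do not depend on $\phi$. It is the sum of $V_k$, which is $O(1)$, and of $\mu$ times a smooth function of $r_k$ that is constant when $r_k=0$. Since $r_k=O(\eps^3)$ in $C^{s_0}$, we obtain \eqref{WU}.
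\end{proof}

\end{document}
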